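# Pathwise approximation of the KPZ equation by coupling exclusion clocks with white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We couple the weakly asymmetric simple exclusion process with the KPZ equation so that their height functions differ by $O(\varepsilon^{1/2-\delta})$, uniformly on compact sets and in every $L^q$. Here $\varepsilon$ is the lattice spacing and $\delta>0$ is arbitrary. This gives a rate of convergence in the theorem of Bertini and Giacomin [5], and the exponent $1/2$ cannot be improved even at a single point. Following the treatment of SDEs by Flint and Lyons [11], we couple the inputs of the two systems by a dyadic construction and then use the stability of the solution map. The dyadic construction is carried out in space, separately in each unit of microscopic time.

**Keywords.** KPZ equation, exclusion process, Wasserstein couplings, Komlós–Major–Tusnády theorem, stochastic heat equation.

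## 1 Introduction

The convergence of the weakly asymmetric simple exclusion process to the KPZ equation [5] is the basic example of weak KPZ universality. Its known proofs use tightness and an identification of the limit, and give no error bound. A pathwise bound requires a white noise that imitates the Poisson clocks of the particle system. The obstacle is that a clock acts only at a local extremum of the height function. Each site therefore receives either no noise or about twice the limiting variance, and a site-by-site coupling makes a relative error of order one. We overcome this and determine the exponent of convergence.

To fix notation, let $\varepsilon\in(0,1)$ and $\beta=\sqrt\varepsilon$. A height function is a map $h:\mathbb Z\to\mathbb Z$ with $|h(x+1)-h(x)|=1$. Each site $x$ carries independent Poisson clocks $P_x^\uparrow$ and $P_x^\downarrow$, of rates $\frac12e^{-\beta}$ and $\frac12e^{\beta}$. When $P_x^\uparrow$ rings at a local minimum, $h(x)$ increases by 2. When $P_x^\downarrow$ rings at a local maximum, $h(x)$ decreases by 2. The slopes of the resulting process $h_t$ form the exclusion process. Set
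$$H^\varepsilon(t,x)=\sqrt\varepsilon\,h_{t/\varepsilon^2}(x/\varepsilon)+\varepsilon^{-2}(\cosh\sqrt\varepsilon-1)\,t,\qquad x\in\varepsilon\mathbb Z,$$
and interpolate linearly in $x$. The KPZ equation is
$$\partial_t\mathcal H=\tfrac12\partial_x^2\mathcal H+\tfrac12(\partial_x\mathcal H)^2+\xi,\tag{1.1}$$
where $\xi$ is space-time white noise. We use the Hopf–Cole solution $\mathcal H=\log\mathcal Z$, where $\mathcal Z$ is the mild solution of $\partial_t\mathcal Z=\frac12\partial_x^2\mathcal Z+\mathcal Z\xi$ started from $e^{\mathcal H_0}$. Initial data are always independent of the clocks and of the noise.

### 1.1 Pathwise approximation theorem

Our hypothesis is a quantitative form of the one in [5].

**Definition 1.1.** Let $\mathcal H_0$ be a random continuous function, whose law does not depend on $\varepsilon$, coupled with $H_0^\varepsilon=H^\varepsilon(0,\cdot)$. The data are *near equilibrium* if for all $q\ge1$ and $\delta\in(0,\frac12)$ there is $C$ such that, for all $\varepsilon$ and all $x,y\in\mathbb R$ with $|x-y|\le1$,
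$$\begin{aligned}
\mathbb Ee^{q|\mathcal H_0(x)|}+\mathbb Ee^{q|H_0^\varepsilon(x)|}&\le Ce^{C|x|},\\
\|\mathcal H_0(x)-\mathcal H_0(y)\|_q&\le Ce^{C|x|}|x-y|^{1/2-\delta},\\
\|H_0^\varepsilon(x)-\mathcal H_0(x)\|_q&\le Ce^{C|x|}\varepsilon^{1/2-\delta}.
\end{aligned}$$

Flat data, $h_0(x)=x\bmod 2$ and $\mathcal H_0=0$, are near equilibrium. So are stationary data, in which $h_0$ is a two-sided simple random walk coupled with a Brownian motion $\mathcal H_0$ by the Komlós–Major–Tusnády (KMT) theorem [19].

Our main result is the following.

**Theorem 1.2.** *Suppose the data are near equilibrium. For each $\varepsilon$ one can construct the exclusion process and the solution of (1.1) on one probability space so that, for all $T,L,\delta>0$ and $q\ge1$,*
$$\Big\|\sup_{t\le T,\ |x|\le L}|H^\varepsilon(t,x)-\mathcal H(t,x)|\Big\|_q\le C\varepsilon^{1/2-\delta},$$
*with $C$ independent of $\varepsilon$. In particular, the same bound holds for the Wasserstein distance $\mathcal W_q$ between the laws of $H^\varepsilon$ and $\mathcal H$, with the uniform metric on $[0,T]\times[-L,L]$ as cost.*

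**Remark 1.3.** In lattice units the theorem concerns about $\varepsilon^{-1}$ sites and a time of order $\varepsilon^{-2}$. On this window the height fluctuates by $\varepsilon^{-1/2}$, and it stays within $\varepsilon^{-\delta}$ steps of a rescaled solution of (1.1). The theorem also gives
$$|\mathbb E\psi(H^\varepsilon)-\mathbb E\psi(\mathcal H)|\le C\varepsilon^{1/2-\delta}$$
for every functional $\psi$ that is 1-Lipschitz in the uniform metric on the window.

The proof compares $Z=e^{H^\varepsilon}$ and $U=e^{\mathcal H}$ in microscopic units. During the time interval $(k,k+1]$, the field $Z$ receives martingale increments $Y_k(x)$, $x\in\mathbb Z$. Conditionally on the past, we couple them with independent Gaussian variables $\Xi_k(x)$ of variance $Z_k(x)^2$, so that the *partial sums in $x$* are close. The variables $\Xi_k(x)/Z_k(x)$ are then completed to a white noise $W$. In the following diagram the vertical arrows are couplings, and the first induces the others:
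$$\begin{array}{ccccccc}
\text{clocks}&\longrightarrow&(Y_k)&\longrightarrow&Z&\longrightarrow&H^\varepsilon\\
&&\updownarrow&&\updownarrow&&\updownarrow\\
&&(\Xi_k),\ W&\longrightarrow&U&\longrightarrow&\mathcal H
\end{array}$$

### 1.2 Previous research

Bertini and Giacomin [5] proved that $H^\varepsilon$ converges in law, using Gärtner's exponential transform [12]. Their theorem has been extended to step data [3], to higher spin [8] and to longer jumps [10, 25]. Other approaches use energy solutions [14, 15] or regularity structures [16]. These results are qualitative. We know of no earlier rate for the convergence of $H^\varepsilon$ to $\mathcal H$ as a process, for any initial condition.

Quantitative results are available in neighbouring settings. Gess and Konarovskyi [13] obtain a rate in the central limit theorem for the *symmetric* exclusion process, for smooth functionals of the field at a fixed time. The limit there is Gaussian. Joseph, Khoshnevisan and Mueller [18] prove strong approximations for lattice heat equations that are already driven by Brownian motions. Joseph [17] proves an invariance principle for heat equations driven by i.i.d. variables. Bodineau and Martin [6] apply the KMT theorem to the i.i.d. weights of last passage percolation. In our problem the noise is a jump noise whose intensity depends on the microscopic configuration.

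### 1.3 Connections with the Flint–Lyons scheme

Flint and Lyons [11] replace the Lévy area increments of Brownian motion by conditionally Gaussian variables. Using Davie's dyadic argument [9], they couple the two sequences so that partial sums are close although individual terms are not. They then transfer the estimate to SDE solutions through the Itô map. We take this strategy from them.

Their dyadic decomposition is in time. It destroys adaptedness, and they compensate by lifting to higher-level rough paths. Ours is in space and preserves adaptedness at integer times. Smoothing by the heat kernel then replaces the lift. After a time $\tau$, an error with bounded partial sums has size $\tau^{-1/2}$, and the squares of these sizes sum to a logarithm.

Three further ingredients are borrowed: Sakhanenko's inequality [21], the device of conditioning on alternate cells from Berkes, Liu and Wu [4], and the heat kernel identity (3.1) of [5]. We use that identity to prove a square-root cancellation for the quadratic variation, at fixed times and on all spatial scales up to the macroscopic one.

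### 1.4 Optimal Wasserstein rate

The exponent in Theorem 1.2 is sharp.

**Proposition 1.4.** *For near-equilibrium data and every $t>0$,*
$$\liminf_{\varepsilon\to0}\ \varepsilon^{-1/2}\,\mathcal W_1\big(\mathcal L(H^\varepsilon(t,0)),\mathcal L(\mathcal H(t,0))\big)\ge\tfrac14 .$$

*Proof.* The variable $H^\varepsilon(t,0)$ lies in a deterministic lattice $c_\varepsilon+\sqrt\varepsilon\,\mathbb Z$. Conditionally on $\mathcal H_0$, the variable $\mathcal Z(t,0)$ has a density [7], so $\mathcal H(t,0)$ has a density. Approximating it in $L^1$ by step functions gives
$$\varepsilon^{-1/2}\,\mathbb E\operatorname{dist}\big(\mathcal H(t,0),\,c_\varepsilon+\sqrt\varepsilon\,\mathbb Z\big)\to\tfrac14 .$$
The expected distance to the lattice is a lower bound for the cost of every coupling. ∎

### 1.5 Outline and notation of the paper

Section 2 collects the facts we need about the two heat equations. Section 3 proves the cancellation in the quadratic variation. Section 4 gives a coupling for locally dependent sums, which Section 5 uses to construct the white noise. Theorem 1.2 is proved in Section 6. Section 7 discusses limitations, and the appendix supplies two auxiliary estimates.

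**Notation.** We now use microscopic units, with times in $[0,T\varepsilon^{-2}]$. We may assume that $\varepsilon$ is small. Constants never depend on $\varepsilon$ or on the position in space and time. For a family of random variables $X$ attached to locations $x$, and deterministic $\Phi$, we write $X\prec\Phi$ if for all $q\ge1$ and $\delta>0$ there is $C$ with
$$\|X\|_q\le C\varepsilon^{-\delta}e^{C\varepsilon|x|}\,\Phi .$$
For a variable attached to two locations, $|x|$ is replaced by $|x|+|y|$. For one attached to an interval of length $O(\varepsilon^{-1})$, any point of the interval may be used.

The relation $\prec$ is stable under products and conditional expectations. It is also stable under maxima of $\varepsilon^{-O(1)}$ variables located within $O(\varepsilon^{-1})$ of each other, as one sees by taking $q$ large. For a sequence $u$ and a finite interval $J\subset\mathbb Z$ we write
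$$u(J)=\sum_{x\in J}u(x),\qquad u^*_J=\max_{z\in J}\Big|\sum_{x\in J,\ x\le z}u(x)\Big|.$$
Finally, $\nabla^+u(x)=u(x+1)-u(x)$, $\nabla^-u(x)=u(x)-u(x-1)$ and $\Delta=\nabla^+\nabla^-$.

## 2 Elements of the Hopf–Cole theory

### 2.1 The two heat equations

Set
$$Z_t(x)=\exp\big(\beta h_t(x)+(\cosh\beta-1)t\big),\qquad U_t(x)=\mathcal Z(\varepsilon^2t,\varepsilon x).$$
Let $g_t$ be the centred Gaussian density of variance $t$, and let $p_t$ be the kernel of $e^{t\Delta/2}$ on $\mathbb Z$. For a space-time white noise $W$,
$$U_t(x)=g_t*U_0(x)+\beta\int_0^t\!\!\int g_{t-s}(x-y)U_s(y)\,W(ds,dy).\tag{2.1}$$
Checking the three local shapes of $h$ gives Gärtner's identity $dZ=\frac12\Delta Z\,dt+\beta\,dM$, where
$$dM_t(x)=\beta^{-1}Z_{t-}(x)\Big[(e^{2\beta}-1)\mathbf 1_{\min}\,d\tilde P_x^\uparrow+(e^{-2\beta}-1)\mathbf 1_{\max}\,d\tilde P_x^\downarrow\Big].\tag{2.2}$$
The tildes denote compensation, and the indicators refer to the shape of $h_{t-}$ at $x$. Thus
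$$Z_t(x)=p_t*Z_0(x)+\beta\int_0^t\sum_yp_{t-s}(x-y)\,dM_s(y).\tag{2.3}$$

The martingales $M(x)$ are orthogonal. Write $d\langle M(x)\rangle_t=Q_t(x)\,dt$ and $F=\varepsilon^{-1}\nabla^+Z\,\nabla^-Z$. At a local extremum, $Q/Z^2=2+O(\beta)$ and $F/Z^2=-1+O(\beta)$. Elsewhere, $Q=0$ and $F/Z^2=1+O(\beta)$. Hence
$$Q=Z^2-F+O(\beta)Z^2.\tag{2.4}$$

### 2.2 Kernel estimates

Set $\pi_\tau(y)=(1+\tau)^{-1/2}\exp(-\lambda|y|/\sqrt{1+\tau})$. The following standard bounds are proved in the appendix.

**Lemma 2.1.** *For every $\lambda>0$ there is $C$ such that*
$$p_\tau\le C\pi_\tau,\qquad|\nabla^\pm p_\tau|+|\partial_\tau p_\tau|\le C(1+\tau)^{-1/2}\pi_\tau .$$
*If $\tau,\tau'\ge1$, $|\tau-\tau'|\le1$, $y\in\mathbb Z$ and $|y-y'|\le1$, then also*
$$|g_{\tau'}(y')-p_\tau(y)|\le C(1+\tau)^{-1/2}\pi_\tau(y).$$

Since $\tau\le T\varepsilon^{-2}$, a factor $e^{C\varepsilon|y|}$ is absorbed by taking $\lambda$ large. We use this without comment when summing $\prec$ estimates against kernels.

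### 2.3 A priori estimates

**Proposition 2.2.** *For near-equilibrium data:*

*(i) $Z_t(x)\prec1$ and $Z_t(x)-Z_s(y)\prec\beta\,(1+|x-y|+|t-s|^{1/2})^{1/2}$.*

*(ii) $U_t(x)\prec1$, and $U_t(x)-U_s(y)\prec\beta\,(|x-y|+|t-s|^{1/2})^{1/4}$ whenever $|x-y|\le1$ and $|t-s|\le1$.*

*(iii) $U_t(x)^{-1}\prec1$.*

Part (i) restates the moment and Hölder estimates of [5, Section 4]; see also [8, 10]. The rates in [5] differ from ours only by a time change and a reparametrisation of $\varepsilon$. Their hypotheses on $Z_0$ follow from Definition 1.1 and $|e^a-e^b|\le|a-b|(e^a+e^b)$. Part (ii) follows from the usual moment bounds and Hölder estimates of spatial order $\frac12-\delta$ for the stochastic heat equation [5, 24]. Part (iii) is derived in the appendix from a theorem of Moreno Flores [20].

Let $N_k(x)$ be the number of rings at $x$ during $(k,k+1]$. It is Poisson with mean $\cosh\beta$, and
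$$\sup_{s\in[k,k+1]}|\log Z_s(x)-\log Z_k(x)|\le2\beta N_k(x)+\varepsilon.\tag{2.5}$$
In particular, $\sup_{s\in[k,k+1]}|Z_s(x)-Z_k(x)|\prec\beta$.

**Lemma 2.3.** *Let $f_s(y)$ be predictable, $q\ge2$ and $\delta>0$. Then*
$$\Big\|\int_0^t\sum_yf_s(y)\,dM_s(y)\Big\|_q^2\le C\varepsilon^{-\delta}\sum_{0\le k<t}\sum_ye^{C\varepsilon|y|}\Big\|\sup_{s\in(k,(k+1)\wedge t]}|f_s(y)|\Big\|_{2q}^2 .$$
*The same bound holds with $M$ replaced by $M'=[M]-\langle M\rangle$.*

*Proof.* Distinct sites never jump together. The jumps of $M(y)$ and $M'(y)$ are bounded by $CZ(y)$ and $CZ(y)^2$. In either case the quadratic variation of the integral is at most
$$C\sum_{k,y}N_k(y)\,\sup_sf_s(y)^2\,\sup_s\big(1+Z_s(y)^4\big),$$
with suprema over the $k$th unit interval. Apply the Burkholder–Davis–Gundy inequality, Minkowski's inequality in $L^{q/2}$ and Hölder's inequality, followed by Proposition 2.2(i) and (2.5). ∎

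## 3 Self-averaging of the quadratic variation

The ratio $Q/Z^2$ is never close to 1. We show that its deviations nevertheless cancel like independent signs, apart from an initial layer.

**Proposition 3.1.** *For intervals $I\subset\mathbb Z$ with $|I|\le2/\varepsilon$,*
$$\sum_{x\in I}\big(Q_t(x)-Z_t(x)^2\big)\prec|I|^{1/2}+|I|(1+t)^{-1/2}.$$

The proof uses the kernel $\kappa_\tau=\nabla^+p_\tau\,\nabla^-p_\tau$. By Lemma 2.1, $|\kappa_\tau|\le C(1+\tau)^{-3/2}\pi_\tau$. As observed in [5],
$$\int_0^\infty\sum_y\kappa_\tau(y)\,d\tau=0,\qquad\int_0^\infty\sum_y|\kappa_\tau(y)|\,d\tau<1.\tag{3.1}$$
Indeed, $\hat p_\tau(\theta)=e^{-\tau(1-\cos\theta)}$, so Parseval's identity gives
$$\int_0^\infty\sum_y\nabla^+p_\tau(y)\,\nabla^+p_\tau(y-j)\,d\tau=\mathbf 1_{j=0}.$$
The case $j=1$ is the first assertion. The second follows from the case $j=0$ and the Cauchy–Schwarz inequality, which is strict because $|\nabla^+p|$ and $|\nabla^-p|$ are not proportional.

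*Proof of Proposition 3.1.* Put $n=|I|$. Since $n\beta\le\sqrt{2n}$, by (2.4) it is enough to estimate
$$S_t(z)=\sum_{x=z}^{z+n-1}F_t(x).$$
Fix $t$. By (2.3), $V_s=p_{t-s}*Z_s$ is a martingale on $[0,t]$ with $V_t=Z_t$. The product rule applied to $\nabla^+V_s(x)\,\nabla^-V_s(x)$ gives
$$\begin{aligned}
F_t(x)={}&\varepsilon^{-1}\nabla^+V_0(x)\nabla^-V_0(x)+\int_0^t\sum_yf_s(x,y)\,dM_s(y)\\
&+\int_0^t\sum_y\kappa_{t-s}(x-y)\,dM'_s(y)+\int_0^t\sum_y\kappa_{t-s}(x-y)Q_s(y)\,ds,
\end{aligned}\tag{3.2}$$
where
$$f_s(x,y)=\beta^{-1}\big(\nabla^+V_{s-}(x)\,\nabla^-p_{t-s}(x-y)+\nabla^-V_{s-}(x)\,\nabla^+p_{t-s}(x-y)\big).$$

Write $\tau=t-s$. The kernels $\nabla^\pm p_\tau$ have sum zero, so Lemma 2.1 and Proposition 2.2(i) give
$$\nabla^\pm V_s(x)=\sum_y\nabla^\pm p_\tau(x-y)\big(Z_s(y)-Z_s(x)\big)\prec\beta(1+\tau)^{-1/4}.$$
By (2.5), the same bound holds for the supremum over a unit interval of times $s$. In particular, the first term of (3.2) is $\prec(1+t)^{-1/2}$.

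We sum the two stochastic integrals over $x\in I$ before estimating them. Both integrands, including their suprema over unit time intervals, are
$$\prec(1+\tau)^{-3/4}\sum_{x\in I}\pi_\tau(x-y).$$
By Cauchy–Schwarz, for $z\in I$,
$$\sum_ye^{C\varepsilon|y|}\Big(\sum_{x\in I}\pi_\tau(x-y)\Big)^2\le C'ne^{C\varepsilon|z|}.$$
Since $(1+\tau)^{-3/2}$ is summable, Lemma 2.3 shows that both integrals contribute $\prec\sqrt n$ to $S_t(z)$.

In the last term of (3.2) we substitute (2.4). The error $O(\beta)Z^2$ contributes $\prec\beta$. The contribution of $Z^2$ is
$$Z_t(x)^2\int_0^t\sum_y\kappa_\tau(y)\,d\tau+\int_0^t\sum_y\kappa_{t-s}(x-y)\big(Z_s(y)^2-Z_t(x)^2\big)\,ds.$$
By (3.1) the first integral equals minus its tail, which is $O((1+t)^{-1/2})$. By Proposition 2.2(i) the second term is $\prec\beta\int_0^t(1+\tau)^{-5/4}d\tau\le C\beta$. Summing over $x$, we obtain
$$S_t(z)=-\int_0^t\sum_y\kappa_{t-s}(z-y)S_s(y)\,ds+E_t(z),\qquad E_t(z)\prec\sqrt n+n(1+t)^{-1/2}.\tag{3.3}$$

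It remains to solve this equation. Fix $q\ge1$ and $\delta\in(0,\frac12)$, put $\gamma=\frac12-\delta$, and define
$$w_t(z)=e^{a\varepsilon|z|}\big(\sqrt n+n(t_0+t)^{-\gamma}\big).$$
Choose $a$ large enough to dominate the exponential weights in the $L^q$ bounds for $E$ and $Z^2$. Then $\sigma=\sup_{t,z}\|S_t(z)\|_q/w_t(z)$ is finite, because $|F|\le CZ^2$. For $s\le t$,
$$\frac{w_s(y)}{w_t(z)}\le e^{a\varepsilon|z-y|}\Big(1+\frac{t-s}{t_0}\Big)^\gamma .$$
Thus (3.3) gives $\sigma\le\vartheta\sigma+C(t_0)\varepsilon^{-\delta}$, where
$$\vartheta=\int_0^{T\varepsilon^{-2}}\sum_y|\kappa_\tau(y)|\,e^{a\varepsilon|y|}(1+\tau/t_0)^\gamma\,d\tau .$$
Because $\gamma<\frac12$, dominated convergence applies as $\varepsilon\to0$ and $t_0\to\infty$, and the limit is less than 1 by (3.1). Fixing a large $t_0$, we get $\sigma\le C\varepsilon^{-\delta}$ for small $\varepsilon$. Finally, $(t_0+t)^{-\gamma}\le C\varepsilon^{-2\delta}(1+t)^{-1/2}$, and $\delta$ is arbitrary. ∎

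## 4 Wasserstein coupling of locally dependent sums

This section does not involve the exclusion process. Whenever a coupling extends variables that are already defined, we realise it with fresh independent randomness. The couplings can be chosen measurably in their parameters, by measurable selection of optimal transport plans [23, Corollary 5.22].

**Theorem 4.1** (Sakhanenko [21]; see also [22]). *Let $q>2$. Independent centred variables $X_1,\dots,X_n\in L^q$ can be coupled with independent $G_i\sim N(0,\mathbb EX_i^2)$ so that*
$$\mathbb E\max_{j\le n}\Big|\sum_{i\le j}(X_i-G_i)\Big|^q\le C_q\sum_{i\le n}\mathbb E|X_i|^q .$$

The next lemma changes the variances of a Gaussian walk. It uses the dyadic scheme of [19, 9] and needs no lower bound on the variances.

**Lemma 4.2.** *Let $J$ be an interval of $n=2^r$ integers and let $a,b:J\to[0,\infty)$. Suppose that $|\sqrt{a(I)}-\sqrt{b(I)}|\le K$ for every dyadic subinterval $I$ of $J$. Then a family of independent $G(i)\sim N(0,a(i))$ can be coupled with a family of independent $G'(i)\sim N(0,b(i))$ so that*
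$$\|(G-G')^*_J\|_q\le C_q(r+1)n^{1/q}K.$$

*Proof.* For a dyadic interval $I$ with halves $I_1,I_2$, choose $\phi\in[0,\pi/2]$ such that
$$\big(\sqrt{a(I_1)},\sqrt{a(I_2)}\big)=\sqrt{a(I)}\,(\cos\phi,\sin\phi).$$
Define $\phi'$ in the same way from $b$. The two vectors are within $\sqrt2K$ of each other, so $\sqrt{b(I)}\,|\phi-\phi'|\le CK$.

Take independent standard Gaussians $\eta_J$ and $(\zeta_I)$, and define recursively
$$\eta_{I_1}=\eta_I\cos\phi+\zeta_I\sin\phi,\qquad\eta_{I_2}=\eta_I\sin\phi-\zeta_I\cos\phi .$$
Each level consists of independent standard Gaussians, and $G(I)=\sqrt{a(I)}\,\eta_I$ is additive. Construct $\eta'$ and $G'$ from the same $\eta_J$ and $(\zeta_I)$, using $b$ and $\phi'$.

We have
$$G(I_1)=G(I)\cos^2\phi+\sqrt{a(I)}\,\zeta_I\cos\phi\sin\phi,$$
and likewise for $G'$. Hence $D=G-G'$ satisfies
$$|D(I_1)-D(I)\cos^2\phi|\le CK(|\eta'_I|+|\zeta_I|).$$
So the partial sum of $D$ at the midpoint of $I$ is a convex combination of its partial sums at the two ends, up to this error. Starting from $|D(J)|\le K|\eta_J|$ and descending through the $r$ levels gives
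$$D^*_J\le C(r+1)K\Big(|\eta_J|+\max_I\big(|\eta'_I|+|\zeta_I|\big)\Big).$$
The maximum is over fewer than $n$ intervals, which proves the claim. ∎

Let $m$ and $\ell$ be powers of two with $2\le m\le\ell/2$. We call the intervals $[j\ell,(j+1)\ell)\cap\mathbb Z$ *blocks*.

**Proposition 4.3.** *Let $(\omega_y)_{y\in\mathbb Z}$ be independent random elements of a Polish space. Let $Y(x)$, $x\in\mathbb Z$, be centred, pairwise uncorrelated variables with all moments, such that $Y(x)$ is a function of $(\omega_y)_{|y-x|<m/2}$. Put $a(x)=\mathbb EY(x)^2$, let $b(x)>0$, and fix $q>2$. Then one can construct independent $\Xi(x)\sim N(0,b(x))$, $x\in\mathbb Z$, such that for every block $J$,*
$$\|(Y-\Xi)^*_J\|_q\le C_q\,\ell^{3/q}\,m\log\ell\;(\Lambda_J+K_J).$$
*Here*
$$\Lambda_J=\max_{\operatorname{dist}(x,J)\le m}\|Y(x)\|_{2q},\qquad K_J=\max_{I\subset J}\big|\sqrt{a(I)}-\sqrt{b(I)}\big|,$$
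*and $I$ ranges over intervals.*

*Proof.* **Step 1: decomposition.** Let $Y_j$ be the sum of $Y(x)$ over $[jm,(j+1)m)$. Let $\Omega_j$ collect the $\omega_y$ with $jm-m/2\le y<jm+m/2$. Then $Y_j$ is a function of $(\Omega_j,\Omega_{j+1})$. With $\mathcal E=\sigma(\Omega_j:j\text{ even})$, set
$$A_i=\mathbb E[Y_{2i-1}+Y_{2i}\mid\mathcal E],\qquad B_i=Y_{2i}+Y_{2i+1}-\mathbb E[Y_{2i}+Y_{2i+1}\mid\mathcal E].$$
Each $A_i$ is a function of $\Omega_{2i}$, so the $A_i$ are independent and centred. Given $\mathcal E$, the $B_i$ are independent and centred. Their conditional variances $v(i)$ are functions of $(\Omega_{2i},\Omega_{2i+2})$. Moreover,
$$\sum_{i=i_0}^{i_1}(Y_{2i}+Y_{2i+1})=\sum_{i=i_0}^{i_1}(A_i+B_i)+\mathbb E[Y_{2i_1+1}-Y_{2i_0-1}\mid\mathcal E].\tag{4.1}$$

The index $i$ corresponds to the cell $[2im,2(i+1)m)$. A block $J$ contains $n=\ell/2m$ cells, and for these cells $\|A_i\|_{2q},\|B_i\|_{2q}\le4m\Lambda_J$. All constructions below are made separately in each block. By the *cost* of a construction we mean the $L^q$ norm of the maximal partial-sum error in $J$.

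**Step 2: the variables $B_i$.** Apply Theorem 4.1 conditionally on $\mathcal E$. At cost $C_qn^{1/q}m\Lambda_J$, it replaces the $B_i$ by conditionally independent $N(0,v(i))$ variables.

We next replace $v$ by $\bar v=\mathbb Ev$. Put $\Lambda'=\|\max_i\sqrt{v(i)}\|_{2q}$, with the maximum over the cells in $J$, so that $\Lambda'\le4n^{1/(2q)}m\Lambda_J$. For an interval $I$ of these cells, let $d=\|v(I)-\bar v(I)\|_q$. The $v(i)$ with $i$ of a given parity are independent. Symmetrisation and Khintchine's inequality therefore give
$$d\le C_q\Big\|\Big(\sum_{i\in I}v(i)^2\Big)^{1/2}\Big\|_q\le C_q\Lambda'\,\|v(I)\|_q^{1/2}\le C_q\Lambda'\,(\bar v(I)+d)^{1/2}.$$
Thus $d\le C_q(\Lambda'\sqrt{\bar v(I)}+\Lambda'^2)$. We use the elementary inequality
$$|\sqrt u-\sqrt w|\le\min\big(|u-w|/\sqrt w,\ |u-w|^{1/2}\big).\tag{4.2}$$
Its first bound when $\bar v(I)\ge\Lambda'^2$, and its second otherwise, yield
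$$\big\|\sqrt{v(I)}-\sqrt{\bar v(I)}\big\|_q\le C_q\Lambda'.$$

There are fewer than $2n$ dyadic intervals. Lemma 4.2, applied conditionally on $\mathcal E$, now produces variables $G_i^B$ at further cost $C_qn^{5/(2q)}\log(2n)\,m\Lambda_J$. Given $\mathcal E$, they are independent $N(0,\bar v(i))$ variables, jointly over all blocks. This conditional law is deterministic, so the family $G^B$ is independent of $\mathcal E$.

**Step 3: the variables $A_i$.** At cost $C_qn^{1/q}m\Lambda_J$, Theorem 4.1 replaces the $A_i$ by independent $G_i^A\sim N(0,\mathbb EA_i^2)$. These are functions of $\mathcal E$ and of fresh randomness, so they are independent of $G^B$. Hence the $G_i^A+G_i^B$ are independent Gaussians of variance $c(i)=\mathbb EA_i^2+\bar v(i)$.

**Step 4: the target variances.** For an interval $I$ of cells, $\sqrt{c(I)}=\|\sum_{i\in I}(A_i+B_i)\|_2$. By (4.1) and the orthogonality of the $Y(x)$, this differs from $\sqrt{a(\tilde I)}$ by at most $2m\Lambda_J$, where $\tilde I$ is the union of the cells. Apply Lemma 4.2 with $K=K_J+2m\Lambda_J$. It gives independent Gaussians whose variances are the sums of $b$ over the cells. Split each of them into independent $\Xi(x)\sim N(0,b(x))$ with the prescribed sum.

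It remains to bound the boundary term in (4.1) and the partial sums inside a cell. Since $\sqrt{b(x)}\le\Lambda_J+K_J$ on $J$, these cost at most $C_q\ell^{1/q}m(\Lambda_J+K_J)$. Adding the costs proves the proposition. ∎

## 5 Coupling the clocks with white noise

We apply Proposition 4.3 in each unit of time. Let $m$ be the smallest power of two that is at least $\max(2,\log^2\varepsilon)$. For $k\ge0$, let $\ell_k$ be the smallest power of two that is at least $\max(2m,\min(k,\varepsilon^{-1}))$. Then, for small $\varepsilon$,
$$\ell_k\le2/\varepsilon,\qquad\ell_k\le2m(1+k),\qquad\sum_{k\le T\varepsilon^{-2}}\ell_k^{-2}\le C.\tag{5.1}$$
The shorter blocks at early times accommodate the initial layer in Proposition 3.1.

Let $\mathcal F_k$ be generated by both initial data, the clocks up to time $k$, and the auxiliary randomness used before time $k$. Write $\mathbb E_k$ for conditional expectation given $\mathcal F_k$, and set
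$$Y_k(x)=M_{k+1}(x)-M_k(x).$$
Define $\hat Y_k(x)$ by the same stochastic integral (2.2), but for the process started from $h_k$ with all clocks at distance at least $m/2$ from $x$ switched off.

Given $\mathcal F_k$, the variable $\hat Y_k(x)$ depends only on the clocks at distance less than $m/2$ from $x$. These variables are conditionally centred and pairwise uncorrelated, since they are integrals against distinct compensated clocks. Also, by (2.2) and (2.5),
$$|Y_k(x)|+|\hat Y_k(x)|\le CZ_k(x)\big(1+N_k(x)\big)e^{2N_k(x)}.\tag{5.2}$$

We have $Y_k(x)=\hat Y_k(x)$ unless the clocks at consecutive sites from $x+m/2$ to $x+1$, or from $x-m/2$ to $x-1$, ring in that order during $(k,k+1]$. This event has probability at most $2(\cosh\beta)^{m/2}/(m/2)!$, which is smaller than every power of $\varepsilon$. Hence
$$Y_k(x)-\hat Y_k(x)\prec\varepsilon^2.\tag{5.3}$$

Apply Proposition 4.3 conditionally on $\mathcal F_k$ to $\hat Y_k$, with block length $\ell_k$ and
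$$a_k(x)=\mathbb E_k\hat Y_k(x)^2,\qquad b_k(x)=Z_k(x)^2.$$
Denote the resulting Gaussians by $\Xi_k(x)$ and the variance mismatch in a block $J$ by $K_{k,J}$. By (5.2),
$$\Lambda_J\le C'_q\max_{\operatorname{dist}(x,J)\le m}Z_k(x),$$
with $C'_q\ge1$ independent of $\varepsilon$. We use an exponent $q=q_\varepsilon$ that tends to infinity so slowly that $C_qC'_q\le\log(1/\varepsilon)$ for small $\varepsilon$. The total prefactor in Proposition 4.3 is then $\varepsilon^{-o(1)}$, so one coupling serves for all moments.

Given $\mathcal F_k$, the variables $\Xi_k(x)/Z_k(x)$ are independent standard Gaussians. Using fresh randomness, extend them to a white noise $W$ on $(k,k+1]\times\mathbb R$ such that
$$\Xi_k(x)=Z_k(x)\,W\big((k,k+1]\times[x,x+1)\big).\tag{5.4}$$
The noise in this slab is independent of $\mathcal F_k$ and measurable with respect to $\mathcal F_{k+1}$. The slabs therefore form a space-time white noise, independent of the initial data. It is a white noise for the filtration
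$$\mathcal G_s=\mathcal F_{\lfloor s\rfloor}\vee\sigma\big(W|_{[0,s]\times\mathbb R}\big).$$
We let $U$ be the solution of (2.1) driven by this $W$. This is the coupling of Theorem 1.2.

**Proposition 5.1.** *Let $D_k=\Xi_k-Y_k$.*

*(i) $D_k(x)$ is $\mathcal F_{k+1}$-measurable and $\mathbb E_kD_k(x)=0$.*

*(ii) For every interval $I$ with $|I|\le\ell_k$, we have $a_k(I)-b_k(I)\prec|I|^{1/2}$.*

*(iii) If $K_{k,J}\prec\Theta$ uniformly in $k$ and $J$, where $\Theta\ge1$ is deterministic, then $(D_k)^*_J\prec\Theta$.*

*Proof.* Part (i) holds by construction.

For (ii), we have $\mathbb E_kY_k(x)^2=\int_k^{k+1}\mathbb E_kQ_s(x)\,ds$. By (5.3), the difference $a_k(I)-b_k(I)$ equals
$$\int_k^{k+1}\mathbb E_k\sum_{x\in I}\big(Q_s(x)-Z_s(x)^2\big)\,ds+\int_k^{k+1}\mathbb E_k\sum_{x\in I}\big(Z_s(x)^2-Z_k(x)^2\big)\,ds$$
up to an error $\prec\varepsilon^2|I|$. The second integral is $\prec\beta|I|\le\sqrt{2|I|}$. The first is $\prec|I|^{1/2}$ by Proposition 3.1, since (5.1) gives $|I|(1+k)^{-1/2}\le\sqrt{2m|I|}$.

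For (iii), fix $q$. For small $\varepsilon$ we have $q_\varepsilon\ge q$, and so
$$\Big(\mathbb E_k\big[(\hat Y_k-\Xi_k)^*_J\big]^q\Big)^{1/q}\le\varepsilon^{-o(1)}\Big(\max_{\operatorname{dist}(x,J)\le m}Z_k(x)+K_{k,J}\Big).$$
Take $L^q$ norms and use Proposition 2.2(i) and (5.3). ∎

## 6 Application to coupling the solutions

We now pass from the inputs to the solutions. Write $\bar t=\lfloor t\rfloor$, $\bar x=\lfloor x\rfloor$ and $\bar Z_t(x)=Z_{\bar t}(\bar x)$. This field is adapted to $(\mathcal G_t)$.

**Proposition 6.1.** *If $K_{k,J}\prec\Theta$ uniformly in $k$ and $J$, where $\Theta\ge1$ is deterministic, then*
$$U_t(x)-\bar Z_t(x)\prec\beta\Theta.$$

*Proof.* By (2.1), (2.3) and (5.4),
$$U_t(x)-\bar Z_t(x)=\beta\int_0^t\!\!\int g_{t-s}(x-y)(U_s-\bar Z_s)(y)\,W(ds,dy)+R_1+R_2+R_3+R_4,\tag{6.1}$$
where
$$\begin{aligned}
R_1&=g_t*U_0(x)-p_{\bar t}*Z_0(\bar x),\\
R_2&=\beta\int_0^t\!\!\int\big(g_{t-s}(x-y)-\mathbf 1_{s<\bar t}\,p_{\bar t-\bar s}(\bar x-\bar y)\big)\bar Z_s(y)\,W(ds,dy),\\
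R_3&=\beta\int_0^{\bar t}\sum_y\big(p_{\bar t-\bar s}-p_{\bar t-s}\big)(\bar x-y)\,dM_s(y),\\
R_4&=\beta\sum_{k<\bar t}\sum_yp_{\bar t-k}(\bar x-y)D_k(y).
\end{aligned}$$

*The discretisation errors.* Definition 1.1 gives $U_0-\bar Z_0\prec\beta$, so in $R_1$ we may replace $U_0$ by $\bar Z_0$. Both kernels have mass one, so we may then subtract $Z_0(\bar x)$ from the initial data. For $t\ge2$, Lemma 2.1 and Proposition 2.2(i) bound the result by $\prec t^{-1/2}\beta t^{1/4}$. For $t\le2$, each convolution is separately $\prec\beta$. Thus $R_1\prec\beta$.

In $R_2$, for $\tau=t-s\ge2$, the squared weighted $L^2$ norm of the kernel difference is $O(\tau^{-3/2})$ by Lemma 2.1. For $\tau\le2$ it is $O(\tau^{-1/2})$. Both bounds are integrable on their ranges, so the Burkholder–Davis–Gundy inequality gives $R_2\prec\beta$. The bound on $\partial_\tau p_\tau$ and Lemma 2.3 give $R_3\prec\beta$ in the same way.

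*The coupling error.* Summation by parts in a block $J$ of length $\ell_k$ gives, for any $\varphi$,
$$\Big|\sum_{y\in J}\varphi(y)D_k(y)\Big|\le(D_k)^*_J\Big(\ell_k^{-1}\sum_{y\in J}|\varphi(y)|+2\sum_{y\in J}|\nabla^+\varphi(y)|\Big).$$
Take $\varphi=p_{\bar t-k}(\bar x-\cdot)$ and sum over the blocks. Lemma 2.1 and Proposition 5.1(iii) yield
$$\sum_yp_{\bar t-k}(\bar x-y)D_k(y)\prec\Theta\big(\ell_k^{-1}+(\bar t-k)^{-1/2}\big).$$
By Proposition 5.1(i), these sums are martingale differences in $k$. Burkholder's inequality and (5.1) therefore give
$$R_4\prec\beta\Theta\Big(\sum_{k<\bar t}\big(\ell_k^{-2}+(\bar t-k)^{-1}\big)\Big)^{1/2}\prec\beta\Theta .$$

*Stability.* Fix $q\ge2$ and $\delta>0$. Choose $a$ to dominate the exponential weights in the $L^q$ bounds for $U$, $Z$ and the $R_i$. Then
$$u(t)=\sup_xe^{-2a\varepsilon|x|}\|U_t(x)-\bar Z_t(x)\|_q^2$$
is bounded on $[0,T\varepsilon^{-2}]$. By (6.1) and the Burkholder–Davis–Gundy inequality,
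$$u(t)\le C\varepsilon^{1-2\delta}\Theta^2+C\varepsilon\int_0^t(t-s)^{-1/2}u(s)\,ds.$$
After rescaling time by $\varepsilon^2$, the coefficient of the integral no longer depends on $\varepsilon$. The singular Gronwall lemma gives $u\le C\varepsilon^{1-2\delta}\Theta^2$. ∎

To take $\Theta=1$ we need a lower bound on $Z$. We obtain it from $U$ by applying Proposition 6.1 twice.

**Corollary 6.2.** $U_t(x)-\bar Z_t(x)\prec\varepsilon^{1/2}$.

*Proof.* By Proposition 5.1(ii),
$$\chi:=\max_{I\subset J}|I|^{-1/2}\,|a_k(I)-b_k(I)|\prec1.$$
The second bound in (4.2) gives $K_{k,J}\le\chi^{1/2}\ell_k^{1/4}\prec\varepsilon^{-1/4}$. Proposition 6.1 then gives the preliminary estimate $U-\bar Z\prec\varepsilon^{1/4}$.

Put
$$\rho=\max_{x\in J}U_k(x)^{-1}\prec1,\qquad\eta=\max_{x\in J}|U_k(x)-Z_k(x)|\prec\varepsilon^{1/4}.$$
If $\rho\eta\le\frac12$, then $Z_k\ge1/(2\rho)$ on $J$, and the first bound in (4.2) gives $K_{k,J}\le2\rho\chi$. Otherwise, trivially, $K_{k,J}\le2\rho\eta K_{k,J}$. In both cases
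$$K_{k,J}\le2\rho\chi+2\rho\eta K_{k,J}\prec1+\varepsilon^{1/4}\varepsilon^{-1/4}.$$
A second application of Proposition 6.1, with $\Theta=1$, finishes the proof. ∎

*Proof of Theorem 1.2.* At an integer point $(k,x)$, let $r=|Z_k(x)-U_k(x)|/U_k(x)$. Corollary 6.2 and Proposition 2.2(iii) give $r\prec\beta$. Moreover, $\log U_k(x)\prec1$, while Definition 1.1 and (2.5) give the crude bound $\log Z_k(x)\prec\varepsilon^{-2}$. Separating the cases $r\le\frac12$ and $r>\frac12$, we obtain
$$|\log Z_k(x)-\log U_k(x)|\le2r+(2r)^5\big(|\log Z_k(x)|+|\log U_k(x)|\big)\prec\beta .$$

On a unit space-time cell, the oscillation of the interpolated field $\log Z$ is $\prec\beta$, by (2.5) and $|\nabla^+h|=1$. For two points of such a cell, Proposition 2.2(ii)–(iii) gives
$$\log U_t(x)-\log U_s(y)\prec\beta\,(|x-y|+|t-s|^{1/2})^{1/4}.$$
By Kolmogorov's continuity theorem, the oscillation of $\log U$ on the cell is also $\prec\beta$.

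The window $[0,T\varepsilon^{-2}]\times[-L/\varepsilon,L/\varepsilon]$ meets $O(\varepsilon^{-3})$ cells, and the weight $e^{C\varepsilon|x|}$ is bounded on it. Taking the maximum over these cells and returning to macroscopic units proves the theorem. ∎

## 7 Concluding remarks

We mention two questions that the proof leaves open.

### 7.1 Logarithmic factors

Theorem 1.2 and Proposition 1.4 determine the exponent, but leave a gap of $\varepsilon^{-\delta}$. By analogy with the KMT theorem, one may expect the uniform error to be $\sqrt\varepsilon$ times a power of $\log(1/\varepsilon)$. Our use of maxima of $Z$ and $U^{-1}$ over macroscopic blocks does not give this precision.

### 7.2 Other data and other models

Step data are not near equilibrium and are not covered. They begin with a single local extremum, so Proposition 3.1 would have to be replaced at early times.

Proposition 4.3 uses only the local dependence and orthogonality of the noise. It may therefore be useful for the polymers of [2] and for other models with an exact Gärtner transform. For the processes of [10, 25], one would also need quantitative bounds on the additional drift terms.

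## Appendix: Heat kernel bounds and negative moments

*Proof of Lemma 2.1.* Let $\mu=\lambda\operatorname{sgn}(y)/\sqrt{1+\tau}$ and $\zeta=\theta+i\mu$. Shifting the contour in the Fourier inversion formula gives
$$p_\tau(y)=\frac1{2\pi}\int_{-\pi}^\pi e^{i\zeta y-\tau(1-\cos\zeta)}\,d\theta.$$
The integrand is bounded by $Ce^{-|\mu y|-c\tau\theta^2}$. Applying $\nabla^\pm$ or $\partial_\tau$ multiplies it by $O(|\zeta|)$. Integration proves the first two bounds.

Similarly, $g_\tau(y)=\frac1{2\pi}\int_{\mathbb R}e^{i\zeta y-\tau\zeta^2/2}d\theta$. On $|\theta|\le\pi$ the two integrands differ by at most $C\tau|\zeta|^4e^{-|\mu y|-c\tau\theta^2}$. The remaining Gaussian integral is $O(e^{-|\mu y|-c\tau})$. Hence $|g_\tau-p_\tau|\le C\tau^{-1}\pi_\tau$ for $\tau\ge1$. The derivative bounds for $g$ allow both of its arguments to be changed by at most one. ∎

*Proof of Proposition 2.2(iii).* We use macroscopic units. Write the solution of the stochastic heat equation started from $\delta_y$ as $g_t(x-y)\Gamma_t(x,y)$. The law of $\Gamma_t(x,y)$ does not depend on $x$ or $y$, and
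$$\mathcal Z(t,x)=\int g_t(x-y)\Gamma_t(x,y)e^{\mathcal H_0(y)}\,dy;$$
see [1, 3]. By [20], $\Gamma_T(0,0)$ has finite negative moments of all orders.

These moments are bounded uniformly for $t\le T$. Indeed, by scaling, $\Gamma_t(0,0)$ has the law of $\Gamma_1(0,0)$ for the noise $t^{1/4}\xi$. Decompose
$$T^{1/4}\xi=t^{1/4}\xi'+(T^{1/2}-t^{1/2})^{1/2}\xi''$$
with independent white noises $\xi'$ and $\xi''$. Conditioning the chaos expansion on $\xi'$ exhibits a copy of $\Gamma_t(0,0)$ as a conditional expectation of a copy of $\Gamma_T(0,0)$. Jensen's inequality gives $\mathbb E\Gamma_t(0,0)^{-q}\le\mathbb E\Gamma_T(0,0)^{-q}$.

A second use of Jensen's inequality, together with the independence of the initial data, yields
$$\mathbb E\mathcal Z(t,x)^{-q}\le\mathbb E\Gamma_T(0,0)^{-q}\int g_t(x-y)\,\mathbb Ee^{-q\mathcal H_0(y)}\,dy\le Ce^{C|x|}.\qquad∎$$
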